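\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\Del}{Del}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Tropical Theta Discriminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The principally polarized abelian varieties with a singular theta divisor
form the Andreotti--Mayer divisor. In every genus, we write the Siegel
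modular form that defines this divisor as the determinant of an explicit
complex, and we factor each of its initial forms into principal
$A$-determinants of Delaunay cells. It follows that the normal fan of its
Newton polyhedron is the second Voronoi fan. We obtain a product formula for
all extreme Fourier coefficients, the tropicalization of the component that
generalizes the Schottky locus in genus four, and the class of the divisor
in every toroidal compactification.
\end{abstract}

\maketitle

\section{Introduction}

Let $\tau$ be a point in the Siegel upper half space $\HH_g$, where $g\ge2$.
For a real symmetric $g\times g$-matrix $T$ we put
$q^T=\exp(\pi i\tr(T\tau))$, and for a column vector $v$ we abbreviate the
matrix $vv^t$ by $v^2$. With $x^a=\exp(2\pi i\,a\cdot z)$, Riemann's theta
function
\[
\theta\;=\;\sum_{a\in\Z^g}q^{a^2}x^a
\]
defines a divisor $\Theta_\tau$ in the abelian variety
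$A_\tau=\C^g/(\Z^g+\tau\Z^g)$. The {\em Andreotti--Mayer locus} $N_0$ is the
set of all $\tau$ for which $\Theta_\tau$ is singular \cite{AM}. It is a
hypersurface \cite{Be}, and it carries multiplicities as the image of the
scheme $\{\theta=\partial_z\theta=0\}$. By work of Mumford \cite{Mu}, Debarre
\cite{De} and Yoshikawa \cite{Yo}, it is the divisor of a Siegel modular form
$\Delta_g$ of weight $(g+3)\,g!/2$, which we call the {\em theta
discriminant}, and
\begin{equation}\label{eq:debarre}
\Delta_g\;=\;\chi_g\cdot J_g^{\,2}.
\end{equation}
Here $\chi_g$ is the product of the even theta constants. The form $J_g$ is
constant for $g\le3$. For $g\ge4$ its divisor $N_0'$ is irreducible in the
moduli space $\mathcal A_g$, and $J_4$ is the Schottky form.

Much less is known for $g\ge5$. Mumford determined the order of $\Delta_g$
along the degenerations of torus rank one, and he used it to prove that
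$\mathcal A_g$ is of general type for $g\ge7$. The absolute value of
$\Delta_g$ has analytic descriptions \cite{KSM,Yo}. The problem of writing
down an equation for $N_0'$ is raised in \cite{Gr}. Our first result, together
with \eqref{eq:debarre}, supplies such an equation.

\begin{theorem}\label{thm:det}
The theta discriminant $\Delta_g$ is the determinant of a complex
\[
0\to C^0\to C^1\to\cdots\to C^{g+1}\to0,\qquad
\dim C^i=\tbinom{g+1}{i}(i+1)^g,
\]
whose matrices are given by the theta constants and theta gradients in
Lemma~\ref{lem:matrices}. With this normalization, all Fourier coefficients
of $\Delta_g$ are integers.
\end{theorem}

Our main goal is to determine the shape of the Fourier series
$\Delta_g=\sum_Ta(T)q^T$. Given a positive definite quadratic form $Q$, we
write $\langle T,Q\rangle=\tr(TQ)$. Let $\ord_Q(\Delta_g)$ be the smallest
value of $\langle T,Q\rangle$ with $a(T)\ne0$, and let the {\em initial form}
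$\init_Q(\Delta_g)$ be the sum of the finitely many terms that attain it. The
{\em tropical theta discriminant} $\trop(N_0)$ consists of all $Q$ for which
this initial form is not a monomial.

For Laurent polynomials with a fixed finite support $A$ and independent
coefficients, the corresponding problem was solved by Dickenstein, Feichtner
and Sturmfels \cite{DFS} by means of the Horn uniformization. That
parametrization does not apply to $\theta$, which has infinitely many terms
whose coefficients depend on only $\binom{g+1}2$ parameters. The answer comes
instead from the geometry of numbers.

Let $\varphi_Q$ be the largest convex function on $\R^g$ that agrees with $Q$
on $\Z^g$. Its domains of linearity form the $\Z^g$-periodic {\em Delaunay
subdivision} $\Del(Q)$. The forms with a common Delaunay subdivision make up
one cone of the {\em second Voronoi fan} \cite{Vo}. Volumes $\Vol$ are
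normalized so that a unimodular simplex has volume one. Sums and products
over a periodic subdivision run over its maximal cells modulo $\Z^g$, unless
stated otherwise.

\begin{theorem}\label{thm:fan}
Two positive definite forms select the same initial form of $\Delta_g$ if and
only if they have the same Delaunay subdivision. The tropical theta
discriminant is the union of the walls of the second Voronoi fan. If
$\TT=\Del(Q)$ is a triangulation, then
\begin{equation}\label{eq:vertex}
\init_Q(\Delta_g)\;=\;\pm\prod_{\sigma\in\TT}\Vol(\sigma)^{\Vol(\sigma)}
\cdot q^{T(\TT)},
\end{equation}
where
\[
T(\TT)\;=\;\frac1{g+2}\,\sum_{\sigma\in\TT}\Vol(\sigma)
\sum_{\text{edges }[a,b]\text{ of }\sigma}(a-b)^2 .
\]
\end{theorem}

This is a consequence of a formula for all initial forms. For a lattice
polytope $\eta$, let $E_\eta$ be the {\em principal determinant} of its vertex
set in the sense of Gel'fand, Kapranov and Zelevinsky \cite{GKZ}, normalized
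as in Section~\ref{sec:toric}. It is a polynomial with one variable $c_a$ for
each vertex $a$. We put $M_\eta=(g+1)!\int_\eta v^2\,dv$.

\begin{theorem}\label{thm:factor}
For every positive definite form $Q$,
\[
\init_Q(\Delta_g)\;=\;\pm\prod_{\eta\in\Del(Q)}
q^{-M_\eta}\,E_\eta\big|_{c_a=q^{a^2}} .
\]
\end{theorem}

Some walls disappear when the theta constants are divided out. Deciding which
ones do is the periodic counterpart of the problem of $\Delta$-equivalence in
\cite[\S5]{DFS}, and it has a complete answer.

\begin{theorem}\label{thm:walls}
For $g\ge4$, the tropicalization of $N_0'=\{J_g=0\}$ is a union of walls of
the second Voronoi fan. A wall is missing from it if and only if the Delaunay
subdivision of that wall has the following two properties.
\begin{enumerate}
\item Every maximal cell is a simplex or an iterated pyramid of volume $2$
over a parallelogram.
\item Every parallelogram lies in exactly $2^{g-2}$ maximal cells.
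\end{enumerate}
\end{theorem}

In Corollary~\ref{cor:toroidal} we extend Mumford's formula for the class of
$N_0$ to all toroidal compactifications of $\mathcal A_g$. We also show that
the second Voronoi compactification is the smallest one in which the closure
of $N_0$ contains no boundary stratum.

Our method combines Cayley's description of discriminants as determinants of
complexes \cite[Ch.~2]{GKZ} with a periodic version of the degeneration
argument in \cite[Ch.~10]{GKZ}. The limit that appears belongs to the
degenerate abelian varieties of Alexeev and Nakamura \cite{AN}. Periodic
secondary polytopes were introduced by Alexeev \cite{Al}, who used them to
prove that the second Voronoi compactification is projective.
Theorem~\ref{thm:fan} realizes such a polytope as the Newton polyhedron of a
classical modular form. Only the divisor $N_0$ is treated here. The higher
Andreotti--Mayer loci, and the enumerative questions at the end of
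\cite[\S5]{DFS}, remain outside the reach of these arguments.

The plan of the paper is this. In Section~\ref{sec:complex} we construct the
complex of Theorem~\ref{thm:det} and identify its determinant with
$\Delta_g$. Section~\ref{sec:toric} evaluates the determinant of a similar
complex attached to a single lattice polytope. In Section~\ref{sec:initial} we
degenerate the first complex to copies of the second, which proves
Theorems~\ref{thm:fan} and~\ref{thm:factor} and the integrality in
Theorem~\ref{thm:det}. Section~\ref{sec:walls} contains the proof of
Theorem~\ref{thm:walls} and the applications to compactifications.

\section{Theta functions and their discriminantal complex}\label{sec:complex}

An exact complex $0\to C^0\to\cdots\to C^{g+1}\to0$ of free modules with
chosen bases has a {\em determinant}, which is an alternating product of
minors of its differentials. We normalize it so that it is the usual
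determinant for a complex $C^g\to C^{g+1}$ with two terms. The following
properties can be found in \cite[Appendix~A]{GKZ}.

\smallskip
\noindent{\bf (D1)} The determinant is a unit. It is a regular function on the
variety of exact complexes, and it is multiplicative, up to sign, in
filtrations by subcomplexes spanned by basis vectors.

\noindent{\bf (D2)} If the basis of $C^i$ is replaced by its image under a
matrix of determinant $\gamma_i$, then the determinant of the complex is
multiplied by $\prod_i\gamma_i^{(-1)^{g-i}}$.

\noindent{\bf (D3)} The determinant is homogeneous in the differential, of
degree $\sum_i(-1)^{g+1-i}\,i\dim C^i$.

\noindent{\bf (D4)} For a generically exact complex over a discrete valuation
ring, the order of the determinant is
$\sum_i(-1)^{g+1-i}\,\mathrm{length}\,H^i$.
\smallskip

We shall repeatedly use that $\sum_i(-1)^{k-i}\binom ki P(i)$ equals $k!$
times the coefficient of $i^k$, for any polynomial $P$ of degree at most $k$.

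Let $\lambda\in\Z^g$ act on $(\C^*)^g\times\C^*$ by
\[
x_j\mapsto e^{2\pi i(\tau\lambda)_j}x_j,\qquad
y\mapsto q^{\lambda^2}x^\lambda y .
\]
The quotient $Y_\tau$ is a $\C^*$-bundle over $A_\tau$. Its functions of
degree $m$ in $y$ are the sections of $L^m$, where
$L=\mathcal O(\Theta_\tau)$. For $n\in\Z^g$ and $m\ge1$ set
\[
e_{n,m}\;=\;q^{n^2/m}x^ny^m .
\]
Pulling back by $\lambda$ turns $e_{n,m}$ into $e_{n+m\lambda,m}$. Hence
$f=y\theta=\sum_ae_{a,1}$ is a function on $Y_\tau$, and so are the theta
functions of level $m$,
\[
\vartheta_r\;=\sum_{n\equiv r\ (m)}e_{n,m},\qquad r\in\Z^g/m\Z^g .
\]
The one-form $df$ vanishes exactly over the singular points of $\Theta_\tau$.

We define $C^i$ as the space of holomorphic $i$-forms on $Y_\tau$ of degree
$m=i+1$ in $y$, and we take $\omega\mapsto df\wedge\omega$ as the
differential. This is the {\em discriminantal complex} $C(\tau)$.

To obtain bases, identify the form $d\log(x^ny^m)$ with the vector
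$(n,m)\in\C^{g+1}$, and write $b_I$ for the standard basis of
$\bigwedge\C^{g+1}$. For $v\in\R^g$ let $u_v$ be the unipotent map
$(n,m)\mapsto(n+mv,m)$, extended to the exterior algebra. A series
$\sum_ne_{n,m}\,\omega_n$ with $\omega_n\in\bigwedge^i\C^{g+1}$ descends to
$Y_\tau$ if and only if $\omega_{n+m\lambda}=u_\lambda\omega_n$. Thus any set
of representatives $r$ for $\Z^g/m\Z^g$ gives a basis of $C^i$, namely
\begin{equation}\label{eq:basis}
\sum_{\lambda\in\Z^g}e_{r+m\lambda,m}\;u_\lambda(b_I),\qquad |I|=i .
\end{equation}
Replacing $b_I$ by $u_{r/m}(b_I)$ is a unipotent change of basis. Up to signs
it produces
\begin{equation}\label{eq:splitbasis}
\vartheta_r\,b_I\quad(|I|=i),\qquad
\tfrac1m\,d\vartheta_r\wedge b_I\quad(|I|=i-1),\qquad
I\subseteq\{1,\dots,g\}.
\end{equation}
By (D2), all these bases give the same function $\det C(\tau)$, up to sign.

\begin{lemma}\label{lem:matrices}
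For $r\in\Z^g/m\Z^g$ and $s\in\Z^g/(m+1)\Z^g$ put
\[
\alpha_{rs}=\sum_wq^{\,w^2/(m(m+1))}\in\C,\qquad
\beta_{rs}=\sum_wq^{\,w^2/(m(m+1))}\,w\in\C^g,
\]
where $w\in\Z^g$ satisfies $w\equiv-r\pmod m$ and $w\equiv-s\pmod{m+1}$. Then
\[
\vartheta_r\,df=\frac1{m+1}\sum_s
\bigl(\alpha_{rs}\,d\vartheta_s+\vartheta_s\,\beta_{rs}\bigr),\qquad
df\wedge d\vartheta_r=\frac{-1}{m+1}\sum_sd\vartheta_s\wedge\beta_{rs}.
\]
These formulas give the matrices of $C(\tau)$ in the bases
\eqref{eq:splitbasis}.
\end{lemma}

\begin{proof}
With $w=ma-n$ we have
\[
e_{a,1}\,e_{n,m}=q^{\,w^2/(m(m+1))}\,e_{n+a,m+1},\qquad
(m+1)\,(a,1)=(n+a,m+1)+(w,0).
\]
For a fixed sum $n+a\equiv s$, the pairs $(a,n)$ with $n\equiv r$ correspond
bijectively to the vectors $w$ in the statement. This proves the first
formula, and the second one follows by exterior differentiation.
\end{proof}

\begin{proposition}\label{prop:modular}
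The function $\det C(\tau)$ is holomorphic on $\HH_g$, its divisor is $N_0$,
and it is a modular form of weight $(g+3)\,g!/2$ for $\Sp_{2g}(\Z)$, with a
character that is trivial for $g\ge3$.
\end{proposition}

\begin{proof}
The $\C^*$-invariant one-forms on $Y_\tau$ give a vector bundle $\mathcal E$
on $A_\tau$, which is an extension of $\mathcal O$ by the trivial bundle
$\Omega^1$. The complex $C(\tau)$ consists of the global sections of the
Koszul complex with terms $\bigwedge^i\mathcal E\otimes L^{i+1}$ defined by
the section $df$ of $\mathcal E\otimes L$. Its terms are iterated extensions
of ample line bundles, so they have no higher cohomology. Hence $C(\tau)$ is
exact for $\tau\notin N_0$, and there its determinant is holomorphic and
non-zero.

At a general point of any component of $N_0$, the theta divisor has finitely
many singular points \cite{Mu}. Take a small transversal disc through such a
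point. The family of abelian varieties over this disc has dimension $g+1$, and
$df$ has isolated zeros on it. The Koszul complex therefore has only one
cohomology sheaf, in degree $g+1$, whose length is that of the zero scheme. By
(D4), this length is the order of the determinant. The first two assertions
follow.

Let $\gamma=\left(\begin{smallmatrix}*&*\\ U&V\end{smallmatrix}\right)$ lie in
a sufficiently small congruence subgroup, and put $j=\det(U\tau+V)$. By the
transformation law of theta functions \cite[Ch.~V]{Ig}, the substitution
\[
z\mapsto{(U\tau+V)^t}^{-1}z,\qquad
y\mapsto y\exp\bigl(-\pi i\,z^t(U\tau+V)^{-1}Uz\bigr)
\]
turns each $\vartheta_r$ of level at most $g+2$ at $\gamma\tau$ into
$j^{1/2}\vartheta_r$ at $\tau$, up to an eighth root of unity. It acts on
$b_1,\dots,b_g$ with determinant $j^{-1}$. Up to such roots of unity,
$C(\gamma\tau)$ is thus obtained from $C(\tau)$ by multiplying the
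differential by $j^{1/2}$ and changing the basis \eqref{eq:splitbasis} of
$C^i$ by a matrix of determinant $j^{a_i}$, where
\[
a_i=(i+1)^g\Bigl(\tfrac12\tbinom{g+1}i-\tbinom g{i-1}\Bigr).
\]
The degree in (D3) is $(g+1)!$, and $\sum_i(-1)^{g-i}a_i=g!$. So the
determinant transforms with weight $(g+1)!/2+g!$, up to eighth roots of unity.

For an arbitrary $\gamma\in\Sp_{2g}(\Z)$, the transform of $\det C$ by
$\gamma$ has the same divisor as $\det C$. The eighth power of their quotient
is a holomorphic modular form of weight zero for a congruence subgroup, and
hence it is constant. Finally, the abelianization of $\Sp_{2g}(\Z)$ has order
two for $g=2$ and is trivial for $g\ge3$.
\end{proof}

From now on we normalize $\Delta_g=\det C(\tau)$. The matrices $T$ in its
Fourier series have bounded denominators, and they are positive semidefinite
by the Koecher principle. For positive definite $Q$ and $t=e^{-\pi s}$ we
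therefore have
\begin{equation}\label{eq:limit}
\init_Q(\Delta_g)(\tau)\;=\;\lim_{s\to\infty}
t^{-\ord_Q(\Delta_g)}\,\Delta_g(\tau+isQ).
\end{equation}

\section{Complexes attached to lattice polytopes}\label{sec:toric}

Let $\eta\subset\R^g$ be a lattice polytope of dimension $k$, with vertex set
$A$ and relative interior $\eta^\circ$. The vectors $(a,1)$, $a\in A$,
generate a sublattice of $\Z^{g+1}$. Let $\iota$ be its index in its
saturation, and normalize volumes with respect to the saturation. In a basis
of the saturation, the differential of
\[
f_\eta\;=\;\sum_{a\in A}c_a\,x^ay
\]
has $k+1$ components $f_0,\dots,f_k$, each supported on $A$. Let $R_A$ be the
$A$-resultant \cite[Ch.~8]{GKZ}. It is an irreducible polynomial over $\Z$ of
total degree $(k+1)\Vol(\eta)/\iota$. We define
\[
E_\eta\;=\;R_A(f_0,\dots,f_k)^\iota .
\]
A linear change of its arguments multiplies $R_A$ by the determinant to the
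power $\Vol(\eta)/\iota$. Hence $E_\eta=\pm\iota^{\Vol(\eta)}E_A^{\,\iota}$,
where $E_A$ is the principal $A$-determinant. Theorem~1.4 in
\cite[Ch.~10]{GKZ} now reads as follows. If heights $w\in\R^A$ induce a
triangulation $\TT$ of $\eta$, then $E_\eta$ has a unique term of lowest
$w$-weight, and it is
\begin{equation}\label{eq:gkz}
\pm\prod_{\sigma\in\TT}\Bigl(\Vol(\sigma)\prod_{a\in\sigma}c_a
\Bigr)^{\Vol(\sigma)} .
\end{equation}

Let $W(m)$ be the span of the monomials $x^ny^m$ with
$n\in m\eta^\circ\cap\Z^g$. We consider the complex $K(\eta)$ with terms
\[
K^i(\eta)\;=\;W(i+1)\otimes\textstyle\bigwedge^i\Z^{g+1},\qquad
0\le i\le g+1,
\]
with differential $df_\eta\wedge$, and with bases $x^ny^m\,b_I$.

\begin{lemma}\label{lem:toric}
Over any field, $K(\eta)$ is exact whenever $E_\eta(c)\ne0$. Its determinant
is $\pm E_\eta$ if $k=g$, and it is $\pm1$ if $k<g$.
\end{lemma}

\begin{proof}
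Extend the chosen basis of the saturated lattice to a basis of $\Z^{g+1}$.
Then $K(\eta)$ splits into $\binom{g-k}l$ copies of a complex $K_l$, shifted
by $l$, for $0\le l\le g-k$. Here $K_l$ is the Koszul complex of
$f_0,\dots,f_k$ with terms $W(j+l+1)\otimes\bigwedge^j\Z^{k+1}$.

Let $f_0,\dots,f_k$ for the moment be arbitrary polynomials supported on $A$.
On the normal toric variety $X_\eta$ we have $W(m)=H^0(\omega_{X_\eta}(m))$,
and for $m\ge1$ the higher cohomology of this sheaf vanishes in every
characteristic \cite{Ms}. If $R_A(f_0,\dots,f_k)\ne0$, then the $f_j$ have no
common zero on $X_\eta$. Their Koszul complex of sheaves is then locally split
exact, and so $K_l$ is exact.

Consequently $K_l$ is split exact over the ring obtained by inverting $R_A$ in
the polynomial ring over $\Z$ in the coefficients of the $f_j$. Its
determinant is a unit in this ring, so it is a power of $R_A$ up to sign. The
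rank of $W(m)$ is a polynomial in $m\ge1$ with leading term
$\Vol(\eta)\,m^k/k!$. By (D3), applied with $k$ in place of $g$, the
determinant has degree $(k+1)\Vol(\eta)$. Thus $\det K_l=\pm R_A^\iota$ for
every $l$. Specializing the $f_j$, we find that $\det K(\eta)$ is, up to sign,
$E_\eta$ raised to the power $\sum_l(-1)^{g-k-l}\binom{g-k}l$. This exponent
is $1$ for $k=g$ and $0$ otherwise.
\end{proof}

The bases that come from theta functions differ from the monomial ones.

\begin{lemma}\label{lem:moment}
Replacing the bases $x^ny^m\,b_I$ by $e_{n,m}\,b_I$ multiplies $\det K(\eta)$
by $q^{-M_\eta}$ if $k=g$, and leaves it unchanged if $k<g$.
\end{lemma}

\begin{proof}
The sum of the matrices $n^2$ over the lattice points $n\in m\eta^\circ$ is a
polynomial in $m\ge1$ of degree at most $k+2$ with constant term zero. This is
\cite[\S4]{BV}, applied to the open simplices of a triangulation. After
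dividing by $m$ we get a polynomial $P(m)$ of degree at most $k+1$. For $k=g$
its leading coefficient is $\int_\eta v^2\,dv$. By (D2), the determinant is
multiplied by $q^{-M}$, where
$M=\sum_i(-1)^{g+1-i}\binom{g+1}iP(i+1)$. This equals $M_\eta$ for $k=g$ and
zero for $k<g$.
\end{proof}

\section{Initial forms and Delaunay subdivisions}\label{sec:initial}

We recall some facts from Voronoi's theory \cite{Vo}; see also
\cite[Ch.~4]{Sch}. The lattice points of a Delaunay cell are its vertices. The
second Voronoi fan is locally finite on the positive definite forms. Its open
cones, the {\em chambers}, correspond to the Delaunay triangulations, and $Q$
lies in the closure of the chamber of $\TT$ if and only if $\TT$ refines
$\Del(Q)$. The closed chambers also contain all rational positive semidefinite
forms. The {\em interpolation error}
\[
\varepsilon_Q\;=\;\varphi_Q-Q
\]
is a non-negative function on $\R^g/\Z^g$.

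\begin{proof}[Proof of Theorem~\ref{thm:factor}]
Fix one cell $\eta$ in each $\Z^g$-orbit of cells of $\Del(Q)$, in all
dimensions. The lattice points $r$ in the sets $m\eta^\circ$ represent
$\Z^g/m\Z^g$, and we use them to form the bases \eqref{eq:basis}.

In the complex $C(\tau+isQ)$, multiply each basis vector with index $r$ by
$t^{m\,\varepsilon_Q(r/m)}$, where $t=e^{-\pi s}$. By (D2) this multiplies the
determinant by $t^\kappa$, for a real number $\kappa$ that depends only on
$Q$. The new basis is given by formula \eqref{eq:basis} with the monomials
\[
e'_{n,m}\;=\;t^{m\,\varphi_Q(n/m)}\,e_{n,m},
\]
where $q$ and $e_{n,m}$ refer to $\tau$. The product $e'_{a,1}e'_{n,m}$ is a
multiple of $e'_{n+a,m+1}$, and the factor is the one for $s=0$ times $t^h$,
with
\begin{equation}\label{eq:convex}
h\;=\;\varphi_Q(a)+m\,\varphi_Q\Bigl(\frac nm\Bigr)
-(m+1)\,\varphi_Q\Bigl(\frac{n+a}{m+1}\Bigr).
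\end{equation}
By convexity $h\ge0$, with equality if and only if $a$ and $n/m$ lie in a
common Delaunay cell. Each matrix entry is an absolutely convergent series
whose terms are multiplied by such powers $t^h$. As $s\to\infty$, the complex
therefore converges to a complex $C_0(\tau)$ in which only the terms with
$h=0$ remain.

Suppose that $h=0$ and $n/m\in\eta^\circ$. Then $(n+a)/(m+1)$ lies in the
relative interior of the smallest cell containing $\eta$ and $a$. That cell is
$\eta$ if $a$ is a vertex of $\eta$, and it has larger dimension otherwise.
Hence the basis vectors that belong to cells of dimension at least $k$ span a
subcomplex of $C_0(\tau)$. The graded complex of this filtration is the direct
sum of the complexes $K(\eta)$, with $c_a=q^{a^2}$ and with the bases
$e_{n,m}\,b_I$.

These coefficients $c_a$ are not independent, so exactness has to be checked.
Choose $Q'$ in a chamber whose closure contains $Q$. The heights
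$Q'(a)=\langle a^2,Q'\rangle$ induce a triangulation on every cell $\eta$. By
\eqref{eq:gkz}, the specialization of $E_\eta$ at $c_a=q^{a^2}$ has a unique
term of lowest $Q'$-weight, and so it is not the zero function of $\tau$. By
Lemma~\ref{lem:toric}, the complex $C_0(\tau)$ is exact for $\tau$ in a dense
open set. For such $\tau$, property (D1) and Lemmas~\ref{lem:toric}
and~\ref{lem:moment} give
\[
\lim_{s\to\infty}t^\kappa\Delta_g(\tau+isQ)\;=\;\det C_0(\tau)
\;=\;\pm\prod_{\dim\eta=g}q^{-M_\eta}E_\eta\big|_{c_a=q^{a^2}}\;\ne\;0 .
\]
Comparison with \eqref{eq:limit} shows that $\kappa=-\ord_Q(\Delta_g)$ and
that the limit is $\init_Q(\Delta_g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fan}]
Let $\TT$ be a Delaunay triangulation, and let $\Phi_\TT$ be the matrix-valued
function on $\R^g$ that is affine on each simplex of $\TT$ and equals $a^2$ at
each $a\in\Z^g$. For $Q$ in the chamber of $\TT$, Theorem~\ref{thm:factor} and
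\eqref{eq:gkz} show that $\init_Q(\Delta_g)$ is a monomial with the
coefficient stated in \eqref{eq:vertex}. Its exponent is
\begin{equation}\label{eq:integral}
\sum_{\sigma\in\TT}\Bigl(\Vol(\sigma)\sum_{a\in\sigma}a^2-M_\sigma\Bigr)
\;=\;(g+1)!\int_{\R^g/\Z^g}\bigl(\Phi_\TT(v)-v^2\bigr)\,dv .
\end{equation}
On a simplex with vertices $a_0,\dots,a_g$ and barycentric coordinates
$\lambda_i$, the integrand is $\sum_{i<j}\lambda_i\lambda_j(a_i-a_j)^2$. The
mean value of $\lambda_i\lambda_j$ is $1/((g+1)(g+2))$. So
\eqref{eq:integral} equals $T(\TT)$, which proves \eqref{eq:vertex}.

Now let $Q$ be positive definite, or rational and positive semidefinite. If
$Q$ is in the closure of the chamber of $\TT$, then a passage to the limit
shows that $T(\TT)$ has the lowest $Q$-weight among all exponents of
$\Delta_g$, and that $\langle\Phi_\TT,Q\rangle=\varphi_Q$. Therefore
\begin{equation}\label{eq:order}
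\ord_Q(\Delta_g)\;=\;(g+1)!\int_{\R^g/\Z^g}\varepsilon_Q(v)\,dv .
\end{equation}

For positive definite $Q$ and an arbitrary Delaunay triangulation $\TT$ we
have $\langle\Phi_\TT,Q\rangle\ge\varphi_Q$, with equality everywhere if and
only if $\TT$ refines $\Del(Q)$. By \eqref{eq:integral} and \eqref{eq:order},
the monomial $q^{T(\TT)}$ occurs in $\init_Q(\Delta_g)$ exactly when $Q$ lies
in the closed chamber of $\TT$. In particular, different chambers have
different exponents $T(\TT)$. The initial form thus determines the set of
closed chambers containing $Q$, and with it the subdivision $\Del(Q)$. It is a
monomial only if $Q$ lies in a chamber. Conversely, $\Del(Q)$ determines the
initial form up to sign by Theorem~\ref{thm:factor}, and the sign is fixed
because the initial form is a subsum of $\Delta_g$.
\end{proof}

\begin{example}\label{ex:principal}
The forms $v_i^2$ and $(v_i-v_j)^2$ in the coordinates $v_1,\dots,v_g$ span
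Voronoi's principal chamber. Its triangulation $\TT_0$ cuts the unit cube into
$g!$ unimodular simplices. For each of these forms of rank one, the integral
in \eqref{eq:order} is $\int_0^1v(1-v)\,dv=1/6$. Hence $\Delta_g$ has the
extreme term $\pm q^{(g+1)!\,G/12}$, where $G$ is the Gram matrix of the root
lattice $A_g$ with diagonal entries $2$ and all other entries $1$. For $g=2$
this is the familiar term $\exp(\pi i(\tau_{11}+\tau_{12}+\tau_{22}))$ of the
cusp form of weight five.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
In view of Proposition~\ref{prop:modular}, only the integrality remains. Take
$Q$ in the principal chamber. Let $\mathcal R$ be the ring of formal series
$\sum b_Tq^T$ with $b_T\in\Z$, in which each exponent is zero or has positive
$Q$-weight, and in which only finitely many terms have weight below any given
bound. The ideal $\mathfrak m$ of series without constant term lies in the
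Jacobson radical of $\mathcal R$.

We multiply the basis vectors \eqref{eq:basis} by monomials in $q$, so that
$e_{n,m}$ is replaced by $q^{m\Phi_{\TT_0}(n/m)}x^ny^m$. The matrix entries
become series with integer coefficients. Their exponents are given by
\eqref{eq:convex} with $\Phi_{\TT_0}$ in place of $\varphi_Q$, so the entries
lie in $\mathcal R$. Modulo $\mathfrak m$ we obtain a complex over $\Z$. As in
the proof of Theorem~\ref{thm:factor}, it is filtered by the complexes
$K(\eta)$ of unimodular simplices, now with all $c_a=1$. For these
$E_\eta=\pm1$, so they are exact over every field, and hence split exact over
$\Z$. By Nakayama's lemma our complex is split exact over $\mathcal R$, and
its determinant lies in $\mathcal R$. This formal determinant is given by the
same alternating product of minors as the analytic one. Thus $\Delta_g$ is a
monomial times an element of $\mathcal R$.
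\end{proof}

\begin{example}
If $Q$ is the identity matrix, then $\Del(Q)$ is the tiling by unit cubes. The
principal determinant of a cube is the product of the hyperdeterminants of its
faces \cite[Ch.~10, Theorem~1.2]{GKZ}. At $c_a=q^{a^2}$, parallel faces give
the same factor up to a monomial. So, up to a monomial,
\[
\init_Q(\Delta_g)\;=\prod_{S\subseteq\{1,\dots,g\},\ |S|\ge2}
\mathrm{Det}\bigl(q^{a^2}:a\in\{0,1\}^S\bigr)^{2^{g-|S|}},
\]
where $\mathrm{Det}$ is the hyperdeterminant of format
$2\times\cdots\times2$.
\end{example}

\section{Theta constants, walls, and toroidal compactifications}
\label{sec:walls}

Initial forms are multiplicative. By \eqref{eq:debarre}, we can pass from
$\Delta_g$ to $J_g$ once we know the initial forms of the even theta constants
\[
\theta[p,b]\;=\sum_{v\in p+\Z^g}(-1)^{v\cdot b}\,q^{v^2},\qquad
p\in\tfrac12\Z^g/\Z^g,\quad b\in\{0,1\}^g,\quad p\cdot b\in\Z .
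\]
For $p=0$ the initial form is $1$. For $p\ne0$ there are $2^{g-1}$ choices of
$b$. The terms of lowest weight come from the shortest vectors $v$ in
$p+\Z^g$. They do not cancel, since $v^2$ determines $v$ up to sign, and since
$v$ and $-v$ have the same coefficient. The points $p+v$ are the lattice
points nearest to $p$. They are the vertices of a centrally symmetric Delaunay
cell with center $p$, and $Q(v)=\varepsilon_Q(p)$. With \eqref{eq:order} we
get
\begin{equation}\label{eq:orderJ}
\ord_Q(J_g)\;=\;\frac{(g+1)!}2\int_{\R^g/\Z^g}\varepsilon_Q(v)\,dv
\;-\;2^{g-2}\sum_{p\in\frac12\Z^g/\Z^g}\varepsilon_Q(p).
\end{equation}
As before, this extends to rational semidefinite forms by a passage to the
limit. In a triangulation $\TT$ the symmetric cells with $p\neq 0$ are exactly
the edges. So the extreme monomials of $J_g$ have the exponents
\[
\tfrac12\,T(\TT)\;-\;2^{g-4}
\sum_{\text{edges }[a,b]\text{ of }\TT\ \mathrm{mod}\ \Z^g}(a-b)^2 .
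\]

The following description of the walls goes back to Voronoi. We include a
short proof.

\begin{lemma}\label{lem:wall}
If $Q$ lies in the relative interior of a wall, then every maximal cell of
$\Del(Q)$ has at most $g+2$ vertices.
\end{lemma}

\begin{proof}
All forms in the hyperplane spanned by the wall are affine on the vertex set
of the cell. So the polynomials of degree at most two restrict to a space of
dimension at most $g+2$ on this set. Suppose that there are $g+3$ vertices,
chosen so that they contain an affine basis. Then there is a non-zero relation
$\sum\ell_aP(a)=0$ on them, valid for all $P$ of degree at most two. Let its
support have $s$ points, and let the affine functions on the support form a
space of dimension $r$. We have $s\le r+2$. This space is isotropic for the
non-degenerate form $\sum\ell_a\xi_a^2$, so $2r\le s$. Hence $r\le2$, and the
support is collinear. At most two vertices are collinear, which forces $r=s$
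and contradicts $2r\le s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walls}]
The initial form of $J_g$ is a monomial on each chamber. Its tropicalization
is the corner locus of the concave function $\ord_Q(J_g)$, so it is a union of
walls. Let $Q$ be in the relative interior of a wall. By
Lemma~\ref{lem:wall}, a maximal cell $\eta$ that is not a simplex is an
iterated pyramid over a unique circuit. The two adjacent chambers triangulate
it differently, so its factor in Theorem~\ref{thm:factor} is not a monomial.

A centrally symmetric cell with $r$ pairs of opposite vertices has dimension
at most $r$, so $2r\le r+2$. It is an edge or a parallelogram. Consider a
parallelogram $\Pi$ with vertices $p\pm u$ and $p\pm v$, and put
\[
B_\Pi\;=\;q^{2u^2}-q^{2v^2}.
\]
The initial form of $\theta[p,b]$ is a constant times
$q^{u^2}+(-1)^{(u-v)\cdot b}q^{v^2}$. The edge vectors $u-v$ and $u+v$ are
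primitive, so $u-v$ is congruent modulo $2$ neither to $0$ nor to $2p$. Hence
each sign occurs for half of the $2^{g-1}$ choices of $b$, and $\Pi$
contributes $B_\Pi^{2^{g-2}}$ to $\init_Q(\chi_g)$.

Let $\eta$ be a maximal cell containing $\Pi$. It is an iterated pyramid over
$\Pi$. The irreducible factors of $E_\eta$ are the discriminants of its faces
\cite[Ch.~10, Theorem~1.2]{GKZ}, and the only one that is not a monomial is
$c_{p+u}c_{p-u}-c_{p+v}c_{p-v}$. Each triangulation of $\eta$ consists of two
simplices of volume $\Vol(\eta)/2$. By \eqref{eq:gkz}, this binomial occurs
with exponent $\Vol(\eta)/2$. At $c_a=q^{a^2}$ it becomes $q^{2p^2}B_\Pi$. We
conclude that, up to a constant and a monomial,
\begin{equation}\label{eq:initJ}
\init_Q(J_g)^2=\prod_\Pi B_\Pi^{\nu(\Pi)}\cdot
{\prod_\eta}'E_\eta\big|_{c_a=q^{a^2}},\qquad
\nu(\Pi)=\sum_{\eta\supset\Pi}\frac{\Vol(\eta)}2-2^{g-2}.
\end{equation}
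Here $\Pi$ runs over the parallelograms modulo $\Z^g$, and the primed product
runs over those maximal cells modulo $\Z^g$ that have a circuit other than a
parallelogram. The sum in $\nu(\Pi)$ is over all maximal cells containing the
fixed parallelogram $\Pi$.

These cells correspond to the vertices of the face dual to $\Pi$ in the
Voronoi tiling of $Q$. That face is a polytope of dimension $g-2$. It is
centrally symmetric because the reflection in $p$ preserves $\Z^g$, and it is
simple because each $\eta\supset\Pi$ is an iterated pyramid over $\Pi$. By the
theorem of B\'ar\'any and Lov\'asz \cite{BL}, such a polytope has at least
$2^{g-2}$ vertices. Since $\Vol(\eta)\ge2$, we obtain $\nu(\Pi)\ge0$, with
equality if and only if $\Pi$ lies in exactly $2^{g-2}$ maximal cells, all of
volume $2$. Finally, \eqref{eq:initJ} is a monomial if and only if the primed
product is empty and all $\nu(\Pi)$ vanish.
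\end{proof}

We now turn to the toroidal compactifications
$\overline{\mathcal A}_g^{\,\Sigma}$ of \cite{AMRT}, regarded as stacks. Here
$\Sigma$ is an admissible fan of positive semidefinite forms. The boundary $D$
has one component $D_\rho$ for each orbit of rays, and we write $Q_\rho$ for
the primitive integer matrix on such a ray. Let $\lambda$ be the Hodge class,
and let $\overline N_0$ be the closure of $N_0$.

\begin{corollary}\label{cor:toroidal}
Let $\Sigma$ be any admissible fan.
\begin{enumerate}
\item The rational divisor class of $\overline N_0$ in
$\overline{\mathcal A}_g^{\,\Sigma}$ is
\[
\frac{(g+3)\,g!}2\,\lambda\;-\;\frac{(g+1)!}2\sum_\rho
\Bigl(\int_{\R^g/\Z^g}\varepsilon_{Q_\rho}\Bigr)D_\rho .
\]
\item The divisor $\overline N_0$ contains no boundary stratum if and only if
$\Sigma$ refines the second Voronoi fan.
\item On the second Voronoi compactification, for all small rational
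$\delta>0$, the boundary $D+\delta\overline N_0$ is log canonical and
$K+D+\delta\overline N_0$ is ample.
\end{enumerate}
\end{corollary}

\begin{proof}
The monomial $q^T$ vanishes to order $\frac12\langle T,Q_\rho\rangle$ along
$D_\rho$. So (1) follows from Proposition~\ref{prop:modular} and
\eqref{eq:order}.

Every stratum has a zero-dimensional stratum in its closure, and the
zero-dimensional strata correspond to the maximal cones of $\Sigma$. The
divisor $\overline N_0$ misses such a point if and only if $\Delta_g$ is a
monomial times a unit in the toric chart around it. This means that a single
exponent of $\Delta_g$ has the lowest weight throughout the cone. By
Theorem~\ref{thm:fan}, that happens exactly when the cone lies in a closed
chamber. This proves (2).

The function $\ord_Q(\Delta_g)$ is $\mathrm{GL}_g(\Z)$-invariant, positive and
concave, and its domains of linearity are the closed chambers. By the
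projectivity criterion in \cite[Ch.~IV, \S2]{AMRT} and by (1), the divisor
$\overline N_0$ on the second Voronoi compactification is
$\mathbb Q$-Cartier and relatively ample over the Satake compactification. The
class $K+D=(g+1)\lambda$ is the pull-back of an ample class from there. Hence
$K+D+\delta\overline N_0$ is ample for small $\delta$. The toroidal boundary
$D$ is log canonical, and its log canonical centers are the closures of the
boundary strata. None of them lies in $\overline N_0$ by (2), and (3) follows.
\end{proof}

Part (2) says that the second Voronoi fan is the coarsest one that gives
$N_0$ a tropical compactification, in the weak sense of meeting all strata
properly; compare \cite{Tev}. Part (3) makes the second Voronoi
compactification a log canonical model. It is a companion to
Shepherd-Barron's theorem \cite{SB} that the first Voronoi compactification is
the canonical model of $\mathcal A_g$ for $g\ge12$.

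\begin{example}
On the ray of rank one, the integral in Corollary~\ref{cor:toroidal} is $1/6$,
and we recover Mumford's boundary coefficient $(g+1)!/12$.

For $g=4$ the second Voronoi fan has one more orbit of rays, given by the Gram
matrix $Q$ of the root lattice $D_4$. Its Delaunay cells are regular
cross-polytopes of circumradius one. On each of them $\varepsilon_Q$ is one
minus the squared distance from the center, and its mean value is $11/15$. At
the fifteen non-zero half-lattice points, $\varepsilon_Q$ takes the value
$1/2$ twelve times and the value $1$ three times. Formula \eqref{eq:orderJ}
gives $\ord_Q(J_4)=44-36=8$. So the Schottky form vanishes to order $4$ along
the second boundary divisor, in agreement with the computation of Harris and
Hulek \cite{HH}.
\end{example}

\end{document}
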